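\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title[Lyapunov exponents on a strip]
{Polynomial and uniform lower bounds for the Lyapunov exponents of the Anderson model on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Anderson model on a strip of width $W$ with any bounded site density, we prove that the positive Lyapunov exponents are at least $cW^{-9}$. The previous bound was exponentially small in $W$. If the potential has an independent Cauchy component, however weak, we obtain a lower bound independent of $W$ and of the energy, together with exponential decay of the Green's function on $\Z^2$. Both arguments use absorbing sites in place of barriers.
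\end{abstract}
\maketitle

\section{Introduction}

Let
\be\label{1.1}
H=\Delta+V
\ee
be the Anderson Hamiltonian on $\Z\times\Z_W$. Here $\Delta$ is the nearest neighbor hopping, and the $V_x$ are IID with a law $\mu$ that includes the coupling constant and satisfies $\int\log(1+|v|)\,d\mu<\infty$. Let $\Phi_N\in Sp(2W)$ be the transfer matrix across $N$ slices at energy $E$, and $s_W(\Phi_N)$ its $W$-th largest singular value. The smallest nonnegative Lyapunov exponent is
$$
\gamma_W(E)=\lim_{N\to\infty}\frac1N\,\E\log s_W(\Phi_N).
$$

The theory of random matrix products shows that $\gamma_W>0$, but gives no estimate; see \cite{B-L}. For $\mu$ of bounded density, Bourgain \cite{B} proved $\gamma_W\ge C^{-W(\log W)^4}$ and conjectured a power of $W$. The conjecture is recorded as open in \cite{D1}, and \cite{B-G-V2} gives $c/W$ as the expected lower bound. A different proof of an exponentially small bound is in \cite{B-G-V1}. For fixed $W$ and small coupling, see \cite{S-B}. Polynomial bounds are known when the slices carry full random matrices, from \cite{S} up to the sharp results of \cite{D1}, \cite{D2}. Those arguments use the randomness of the off-diagonal entries, which \eqref{1.1} lacks. On $\Z^2$, the recent preprint \cite{O} proves pure point spectrum at every disorder for uniformly distributed $V_x$. It does not assert exponential decay, and we have not examined what its intermediate estimates yield on strips for that law.

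We prove Bourgain's conjecture. For every $\mu$ of bounded density,
\be\label{1.2}
\gamma_W(E)\ge cW^{-9}
\ee
(Corollary \ref{C4}). We then obtain the optimal order for potentials of the form
\be\label{1.3}
V_x=U_x+\lambda Z_x,\qquad\lambda>0,
\ee
where the $Z_x$ are independent standard Cauchy variables and $U$ is any IID field independent of them. In this case
\be\label{1.4}
\gamma_W(E)\ge c(\lambda)>0\quad\text{for all $W$ and all $E$}
\ee
(Corollary \ref{C10}). The order cannot be improved, since by the Thouless formula the mean of the $W$ exponents stays bounded as $W\to\infty$. The proof of \eqref{1.4} also gives exponential decay of fractional moments of the Green's function on $\Z^2$, at every energy and every $\lambda>0$. The bound \eqref{1.2} holds for any cross-section with $W$ sites and bounded degree. In that generality we get $c/W$ for the potentials \eqref{1.3} (Corollary \ref{C5}).

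One expects \eqref{1.4} for every bounded density. We do not prove this, and the exponent $9$ is surely not optimal. Singular laws such as the Bernoulli law are not covered.

For \eqref{1.2} we bound $\gamma_W$ below by a rate of information. This idea goes back to Furstenberg and Ledrappier \cite{Le} and is also used in \cite{D2}. To estimate the rate, we give the sites of a sparse random set a common potential and continue it into the complex plane, where these sites absorb. For \eqref{1.4} we use Lloyd's observation \cite{Ll} that averaging over a Cauchy potential amounts to absorption. A Brownian interpolation of the Cauchy law also appears in \cite{Sa}, and absorbing sites are the voltage probes of \cite{Bu}. The energy \eqref{5.5}, its monotonicity when a site is closed, and the plan of exploiting the convergence of the energy of linear functions in dimension two are due to \cite{O}. We use them differently in Lemmas \ref{L7}--\ref{L9}, and we do not rely on any result of \cite{O}.

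We will use the Wegner bound in the form of \cite[Lemma 1]{B}. If $T$ is selfadjoint and $V$ has independent entries of bounded density on a set $\Omega$, then
\be\label{1.5}
\mathbb P\big[\Vert R_\Omega(T+V)^{-1}R_\Omega\Vert>t\big]\le C|\Omega|/t,
\ee
where $R_\Omega$ is the restriction to $\Omega$. In particular, for $s<1$, averaging over $V_x$ and $V_y$ alone bounds the $s$-th moment of $(T+V)^{-1}(x,y)$.

All inverses below exist almost surely. Indeed, if $\Im V\le0$, a null vector of $T+V$ vanishes wherever $\Im V<0$. It therefore remains a null vector when these entries are given random real values. In \S\S2--4 constants may depend on $\mu$ and on a bound for $|E|$. In \S\S5--7 they depend only on $\lambda$.

\section{Use of the mutual information}

Let $\Lambda=[1,N]\times\Z_W$ and $G_N=(H_\Lambda-E)^{-1}$, and let $G_N(1,N)$ be the block of $G_N$ between the two extreme slices. Write $\psi_n$ for the restriction of a function $\psi$ to the slice $n$. A solution of $H\psi=E\psi$ with $\psi_0=0$ satisfies $\psi_1=-G_N(1,N)\psi_{N+1}$. Hence $G_N(1,N)$ is invertible, and the min-max principle gives
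\be\label{2.1}
s_W(\Phi_N)\ge\Vert G_N(1,N)\Vert^{-1}.
\ee

Take real unit vectors $\xi,\xi'$ supported on the slices $1$ and $N$, and one more independent standard Cauchy variable $Z_*$. Set
$$
\cH=H_\Lambda-E+Z_*\,\xi'\otimes\xi',\qquad X=\langle\xi,\cH^{-1}\xi\rangle.
$$
A \emph{block} of length $\ell$ is a set $B=I\times\Z_W$, where $I\subset[2,N-1]$ is an interval with $\ell$ points. Given $B$, we freeze the potential to its left. Let $\E'$ be the average over $Z_*$ and over the potential to the right of $B$. For $\Im z_0>0$ put
\be\label{2.2}
r=\frac{\bar z_0}{z_0}\cdot\frac{X-z_0}{X-\bar z_0},\qquad u=u(V_B)=\E'r.
\ee

\begin{lemma}\label{L1}
Let the $V_x$ be independent with uniformly bounded densities. Assume that for all $N,\xi,\xi'$, all blocks of length $\ell$ and almost all frozen potentials,
$$
\E u=0\quad\text{implies}\quad\E|u|^2\ge h.
$$
Then, with $C_W$ independent of $N$,
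\be\label{2.3}
\E\log\Vert G_N(1,N)\Vert\le C_W-\frac{hN}{4\ell}.
\ee
\end{lemma}

\begin{proof}
Put $\theta=\langle\xi,G_N\xi'\rangle$ and $b=\langle\xi',G_N\xi'\rangle$. For almost all $\xi,\xi'$ we have $\theta\ne0$ almost surely. Since
$$
X=\langle\xi,G_N\xi\rangle-\frac{Z_*\theta^2}{1+Z_*b},
$$
the conditional density of $X$ given $V$ is at most $(1+Z_*b)^2/\pi\theta^2$. The mutual information $\mathcal I(X;V)$ is at most the mean relative entropy of this conditional law with respect to any fixed law. Choosing the Cauchy law and using \eqref{1.5},
\be\label{2.4}
\mathcal I(X;V)\le\E\log\frac{(1+X^2)(1+Z_*b)^2}{\theta^2}\le C_W-2\,\E\log|\theta|.
\ee

Now fix a block and the potential to its left. The conditional law $\nu$ of $X$ has no atoms. It therefore has a conformal barycenter \cite{D-E}, that is, a point $z_0$ with $\int r\,d\nu=0$. Let $\nu_{V_B}$ be the law of $X$ conditioned also on $V_B$. As $|r|=1$, we have $|u|\le\Vert\nu_{V_B}-\nu\Vert_{L^1}$. By Pinsker's inequality, the conditional mutual information of $X$ and $V_B$ is at least $\frac12\E|u|^2\ge h/2$.

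Applying the chain rule to consecutive blocks gives $\mathcal I(X;V)\ge hN/2\ell-C$. Combine this with \eqref{2.4} and average $\xi,\xi'$ over their unit spheres. The average of $\log|\theta|$ is at least $\log\Vert G_N(1,N)\Vert-C_W$, and \eqref{2.3} follows.
\end{proof}

\section{Construction of absorbers}

Keep $B$, the frozen potential and $z_0$ fixed. We allow the potential on $B$ to take complex values $w_x$ with $\sigma_x=-\Im w_x\ge0$. Set
$$
\cL=\cH-\frac{\xi\otimes\xi}{\bar z_0},\qquad
\kappa=\frac{\Im z_0}{|z_0|^2},\qquad\psi=\sqrt\kappa\,\cL^{-1}\xi.
$$
Then
\be\label{3.1}
r=1+2i\sqrt\kappa\,\langle\xi,\psi\rangle,\qquad
|r|^2+4\sum_x\sigma_x|\psi(x)|^2=1,\qquad
\frac{\partial r}{\partial w_x}=-2i\,\psi(x)^2.
\ee
The first identity is the rank one resolvent formula. The second follows by taking the imaginary part of $\langle\psi,\cL\psi\rangle$, and the third by differentiating the first. In particular $r$ and $u$ are holomorphic and bounded by $1$ in the lower half-planes.

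Let $K\le|B|$ and $p=K/|B|$. Independently put each site of $B$ in $\Omega_1$ with probability $p/2$, in $\Omega_2$ with probability $p/2$, and in neither otherwise. Write $\Omega=\Omega_1\cup\Omega_2$. Let $F(\zeta_1,\zeta_2)$ be the value of $u$ when the potential equals $\zeta_j$ on $\Omega_j$ and $V$ on $B\setminus\Omega$. Fix a point $\zeta_0=v_0-i\sigma$ with $\sigma>0$, and let
$$
\mathcal D=\{(\zeta_1,\zeta_2):|\zeta_j-\zeta_0|\le\sigma/2\}.
$$

\begin{lemma}\label{L2}
There are $C_1,c>0$, depending also on $\zeta_0$, such that for $\ell\ge K\ge C_1W^{21/10}$
\be\label{3.2}
\mathbb P\Big[\sup_{\mathcal D}|F|\ge cK^{-1/2}\Big]\ge\frac1{48}.
\ee
\end{lemma}

\begin{proof}
Take $\zeta_1=\zeta_2=\zeta_0$, $s=20/21$ and $m_x=\E|\psi(x)|^s$. We first show that
\be\label{3.3}
\sum_{x\in B}m_x\le C|B|K^{-s/2}.
\ee
As a function of $w_x$ alone, $\psi(x)=\phi/(w_x-\Sigma)$ with $\Im\Sigma\ge0$. Letting $w_x\to\bar\Sigma$ in the second identity of \eqref{3.1} gives $|\phi|^2\le\Im\Sigma$. Since the density is bounded, $m_x\le C$.

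Let $\psi^x$ be the solution obtained by setting $w_x=\zeta_0$ and leaving the other sites unchanged. It is independent of $V_x$ and of the event $x\in\Omega$. So \eqref{3.1} gives $4\sigma p\sum_{x}\E|\psi^x(x)|^2\le1$, and hence
$$
\sum_{x\in B}\E|\psi^x(x)|^s\le C|B|K^{-s/2}.
$$
Let $R$ be a large constant. There are three cases. If $x\in\Omega$, then $\psi(x)=\psi^x(x)$. If $x\notin\Omega$ and $|V_x|\le R$, then
$$
|\psi(x)|\le|\psi^x(x)|\Big(1+\frac{R+|\zeta_0|}{|V_x-\Sigma|}\Big),
$$
and the last factor has a bounded $s$-th moment in $V_x$. If $x\notin\Omega$ and $|V_x|>R$, the equation $\cL\psi(x)=0$ gives $|\psi(x)|^s\le\frac18\sum_{y\sim x}|\psi(y)|^s$. Therefore
$$
m_x\le C\,\E|\psi^x(x)|^s+\tfrac18\sum_{y\sim x}m_y.
$$
Sum this over the interior slices of $B$, and use $m_x\le C$ on the two extreme ones. As $W\le|B|/K$, we obtain \eqref{3.3}. Consequently there are adjacent slices $n,n+1$ of $B$ on which $\sum m_x\le CWK^{-s/2}$.

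Next we show that $\psi|_\Omega$ hardly depends on what lies to the right of $B$. By \eqref{3.1},
$$
Y=\big(r,\ 2\sqrt\sigma\,\psi|_\Omega\big)\in\mathbb C\oplus\ell^2(\Omega)
$$
is a unit vector. Let $\tilde\psi,\tilde r,\tilde Y$ correspond to an independent copy of the variables averaged by $\E'$, and put $\chi=\psi-\tilde\psi$. Then $\cL\chi=0$ on the slices $\le n$. Multiplying by $\bar\chi$, summing over these slices and taking imaginary parts,
$$
\tfrac14|r-\tilde r|^2+\sigma\sum_{x\in\Omega,\ \text{slices}\le n}|\chi(x)|^2\le\Vert\chi_n\Vert\,\Vert\chi_{n+1}\Vert.
$$
In the same way,
$$
\sigma\sum_{x\in\Omega,\ \text{slices}>n}|\psi(x)|^2\le\Vert\psi_n\Vert\,\Vert\psi_{n+1}\Vert,
$$
and likewise for $\tilde\psi$. Hence $\E\Vert Y-\tilde Y\Vert^s\le CWK^{-s/2}$. Since $\Vert Y-\tilde Y\Vert\le2$, the variance $\mathcal V=\E'\Vert Y-\E'Y\Vert^2$ satisfies $\E\mathcal V\le1/16$ for $C_1$ large. So with probability at least $1/4$ we have both $\mathcal V\le1/4$ and $|\Omega|\le2K$.

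On this event, by the third identity of \eqref{3.1},
$$
|u|^2+2\sigma\sum_{x\in\Omega}\Big|\frac{\partial u}{\partial w_x}\Big|
=|u|^2+\sum_{x\in\Omega}|\E'Y_x^2|\ge\Vert\E'Y\Vert^2-\mathcal V=1-2\mathcal V\ge\frac12.
$$
Thus either $|F(\zeta_0,\zeta_0)|\ge1/2$, or $\sum_{x\in\Omega}|\partial u/\partial w_x|^2\ge c/K$. Nothing so far depends on how $\Omega$ is split into $\Omega_1$ and $\Omega_2$. The derivative of $F(\zeta_0+t,\zeta_0-t)$ at $t=0$ is $\sum_{x\in\Omega}\pm\,\partial u/\partial w_x$, with independent random signs. In the second case, the Paley--Zygmund inequality shows that its modulus is at least $cK^{-1/2}$ with probability at least $1/12$. Cauchy's estimate now gives \eqref{3.2}.
\end{proof}

\section{Return to real potentials}

By Lebesgue's differentiation theorem there are $c_1>0$ and a set $A\subset\mathbb R$ with $0<|A|\le1$ such that
$$
\mu([v,v+\delta])\ge c_1\delta\quad\text{for }v\in A,\ 0<\delta\le c_1.
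$$
Let $v_0$ be a density point of $A$. Choose $\sigma$ so small that $A$ has harmonic measure at least $0.96$ in the lower half-plane, seen from every $\zeta$ with $|\zeta-\zeta_0|\le\sigma/2$. This fixes $\zeta_0$. Set $K=C_1W^{21/10}$ and $q=11/20$.

\begin{lemma}\label{L3}
If $\ell=\lceil C_2K^{3+q}/W\rceil$ with $C_2$ large, then $\Vert u\Vert_{L^2(\mu^{\otimes B})}\ge cK^{-q}$.
\end{lemma}

\begin{proof}
Let $\zeta\in\mathcal D$, and let $P_\zeta$ be the product of the two harmonic measures. It has bounded density, and $P_\zeta(A^2)\ge10/11$. As $F$ is holomorphic and $|F|\le1$, Jensen's inequality gives
$$
\log|F(\zeta)|\le\int_{A^2}\log|F|\,dP_\zeta\le\frac{10}{11}\log\Big(C\int_{A^2}|F|\Big).
$$
By Lemma \ref{L2},
\be\label{4.1}
\E\int_{A^2}|F|\ge cK^{-q}.
\ee

We now bound the left side from above. Let $0<\delta\le c_1$ and $(\zeta_1,\zeta_2)\in A^2$. Define a random real potential $V^*$ on $B$ as follows. Off $\Omega$ it equals $V$. On $\Omega_j$ its values are drawn independently from $\mu$ conditioned on $[\zeta_j,\zeta_j+\delta]$. After averaging over $\Omega_1,\Omega_2$, the entries of $V^*$ are IID. Their law has a density $1+p(k-1)$ with respect to $\mu$, where $\int k\,d\mu=1$ and $0\le k\le1/c_1\delta$. So the density of $V^*$ with respect to $\mu^{\otimes B}$ has second moment at most
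$$
\Big(1+\frac{p^2}{c_1\delta}\Big)^{|B|}\le\exp\frac{K^2}{c_1\delta|B|}.
$$
If $|B|\ge K^2/c_1\delta$, the Cauchy--Schwarz inequality yields
\be\label{4.2}
\E|u(V^*)|\le2\Vert u\Vert_2.
\ee

To compare $u(V^*)$ with $F(\zeta_1,\zeta_2)$ we use monotonicity. For real $w$, let $n_t(w)$ be the number of negative eigenvalues of $\cH+t\,\xi\otimes\xi$. Let $\Theta(w)$ be the average of $n_t(w)$ over $t$, with respect to harmonic measure at $-1/z_0$. The function $t\mapsto n_t$ has a single jump, of size $-1$, at $t=-1/X$. It follows that $r=e^{2\pi i\Theta}$. Moreover, $\Theta$ is nonincreasing in each $w_x$, and it changes by at most $j$ when $j$ coordinates are changed.

Write $\Theta(\zeta_1,\zeta_2)$ for its value when $w=\zeta_j$ on $\Omega_j$. Then
$$
|u(V^*)-F(\zeta_1,\zeta_2)|\le2\pi\,\E'\big[\Theta(\zeta_1,\zeta_2)-\Theta(\zeta_1+\delta,\zeta_2+\delta)\big].
$$
The total variation of $\Theta$ in $\zeta_j$ is at most $|\Omega_j|$. Hence the integral of the bracket over $A^2$ is at most $\delta|\Omega|$. Together with \eqref{4.1} and \eqref{4.2},
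$$
cK^{-q}\le2\Vert u\Vert_2+2\pi K\delta.
$$
Take $\delta=c_2K^{-1-q}$ with $c_2$ small, and then $C_2\ge1/c_1c_2$.
\end{proof}

Lemma \ref{L1} now applies with $h=cK^{-2q}$, and
$$
h/\ell\ge cWK^{-3-3q}\ge cW^{-9}.
$$
By \eqref{2.1} we have proved the following.

\begin{corollary}\label{C4}
Let $\mu$ have a bounded density and let $E_0>0$. There is $c=c(\mu,E_0)>0$ such that
$$
\gamma_W(E)\ge cW^{-9}\quad\text{for all }W\ge1,\ |E|\le E_0.
$$
\end{corollary}

The cross-section entered only through the choice of $R$ and of the factor $\frac18$ in Lemma \ref{L2}. So $\Z_W$ may be replaced by any graph with $W$ vertices and bounded degree, with $c$ depending also on the degree.

\section{Use of the Cauchy distribution}

From now on $V$ has the form \eqref{1.3}. Let $Q$ be a finite set of sites, and condition on $U$. A \emph{state} is a vector $w\in\mathbb C^Q$ with $\sigma_x=-\Im w_x\ge0$. A site $x$ is \emph{open} if $\sigma_x>0$, \emph{closed} if $\sigma_x=0$, and \emph{fresh} if $w_x=-i\lambda$. Define
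\be\label{5.1}
\begin{gathered}
G=(\Delta_Q+U-E+w)^{-1},\qquad S=1+2i\sqrt\sigma\,G\sqrt\sigma,\\
T_{ab}=|S_{ab}|^2,\qquad\ve_y=1-T_{yy}.
\end{gathered}
\ee
The matrix $S$ is symmetric, and it is unitary because $\Im G=G^*\sigma G$. Hence $T$ is symmetric and stochastic. Closed sites have $\ve_y=0$.

Attach to each site an independent planar Brownian motion started at $-i\lambda$. Its exit point from the lower half-plane has the law of $\lambda Z_x$. A \emph{move} at $y$ runs this motion up to a stopping time no later than the exit. To \emph{close} $y$ is to run it until the exit. In whatever adapted order the moves are made, the final values are the independent variables $\lambda Z_x$.

Mark by a prime the quantities after a move at $y$. If $\ve_y=0$, then $T$ is unchanged. Otherwise the rank one resolvent formula gives, for $a,b\ne y$,
\be\label{5.2}
S'_{ab}=S_{ab}+\beta S_{ay}S_{yb},\qquad\beta=\frac z{1-zS_{yy}},\qquad z=\frac{w_y'-w_y}{w_y'-\bar w_y}.
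\ee
In terms of $\omega=(z-\bar S_{yy})/(1-zS_{yy})$, the same formula gives
\be\label{5.3}
\beta=\frac{\omega+\bar S_{yy}}{\ve_y},\qquad\ve_y'=1-|\omega|^2.
\ee
Both $z$ and $\omega$ are time-changed Brownian motions in the unit disc, started at $0$ and $-\bar S_{yy}$. Thus $\E\beta=0$. With $\tau=\E|\beta|^2$, we get $\E T'_{ab}=T_{ab}+\tau T_{ay}T_{yb}$ for $a,b\ne y$. The row sums determine the remaining entries, so
\be\label{5.4}
\E T'_{ab}=T_{ab}+\tau q_aq_b\quad\text{for all }a,b,\qquad q_a=T_{ay}-\delta_{ay}.
\ee
When $y$ is closed, $z$ is uniform on the circle and $\tau=1/\ve_y\ge1$. By \eqref{5.4}, each $\ve_a$ is a supermartingale under moves. So is the energy of a real function $f$,
\be\label{5.5}
\cE(f)=\frac12\sum_{a,b}T_{ab}(f_a-f_b)^2,\qquad
\E\,\cE'(f)=\cE(f)-\tau\Big(\sum_aq_af_a\Big)^2.
\ee

A first consequence requires no geometry.

\begin{corollary}\label{C5}
For the potentials \eqref{1.3}, any cross-section with $W$ sites and any $E$,
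$$
\gamma_W(E)\ge\frac{\lambda^4}{4(1+\lambda^2)^2\,W}.
$$
\end{corollary}

\begin{proof}
Apply Lemma \ref{L1} conditionally on $U$, with $B$ a single slice $n$. Since $r$ is bounded and holomorphic, averaging over $Z_x$ amounts to making $x$ fresh, and averaging over $Z_*$ amounts to setting $Z_*=-i$. So $\E u=0$ means that $r=0$ when all slices $\ge n$ are fresh and $Z_*=-i$.

In that state $\Vert\psi_{n+1}\Vert\le\Vert\psi_n\Vert/\lambda$. The flux identity used in \S3 then gives
$$
1\le4\lambda\Vert\psi_n\Vert^2+4\Vert\psi_n\Vert\,\Vert\psi_{n+1}\Vert\le4(\lambda+\lambda^{-1})\Vert\psi_n\Vert^2.
$$
As in \eqref{5.2}, closing one site $y\in B$ changes $r$ by $-4\lambda\beta\,\psi(y)^2$. This is $\E[u\,|\,Z_y]$. These functions are orthogonal for different $y$, so
$$
\E|u|^2\ge\sum_{y\in B}\big(4\lambda|\psi(y)|^2\big)^2\ge\frac{\lambda^4}{(1+\lambda^2)^2\,W}.
$$
Average \eqref{2.3} over $U$ and use \eqref{2.1}.
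\end{proof}

Now let $Q\subset\Z^2$. Fresh sites screen, by a variant of the Combes--Thomas argument \cite{C-T}. Let $\varrho(a,b)$ be the minimum, over paths from $a$ to $b$ in $Q$, of the number of edges with two fresh endpoints.

\begin{lemma}\label{L6}
In every state, $|S_{ab}-\delta_{ab}|\le4e^{-c\varrho(a,b)}$.

Let $P\subset Q$, and suppose that every edge from $P$ to $Q\setminus P$ has two fresh endpoints. Let $\partial P$ be the set of these endpoints, and let $S^P$ be the matrix \eqref{5.1} of $P$, extended by the identity. Then
\be\label{5.6}
|S_{ab}-S^P_{ab}|\le C|Q|\,e^{-c\varrho(a,\partial P)}\qquad(a\in P,\ b\in Q).
\ee
\end{lemma}

\begin{proof}
Conjugating $G^{-1}$ by $e^{c\varrho(\cdot,b)}$ adds a matrix supported on the fresh sites. Its norm is at most $4(e^c-1)\le\lambda/2$ for $c$ small. The conjugated matrix $D$ therefore satisfies $-\Im D\ge\sigma/2$. This implies $\Vert\sqrt\sigma D^{-1}\sqrt\sigma\Vert\le2$, which is the first claim.

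For \eqref{5.6}, write $G_{ab}-G^P_{ab}=-\sum G^P_{ax}G_{yb}$, summed over the edges $(x,y)$ leaving $P$. Since $\sigma_x=\sigma_y=\lambda$, the first claim applies to both factors.
\end{proof}

\section{Conductance of an annulus}

Let $\cE$ be the sum of the energies of the two coordinate functions, and put
$$
d_y=\sum_aT_{ay}(a-y),\qquad M_y=\sum_aT_{ay}|a-y|^2.
$$
Thus $\sum_yM_y=2\cE$, and a move at $y$ lowers $\cE$ by $\tau|d_y|^2$ on average.

Fix a set $\cF\subset Q$ of sites that will not be moved, and call the other sites \emph{free}. For a given state, let $\Gamma\ge0$ be the expected decrease of $\cE$ when all open free sites are closed. The expected final energy is a martingale. So a move at a free site $y$ also lowers $\Gamma$ by $\tau|d_y|^2$ on average. In particular,
\be\label{6.1}
|d_y|^2\le\Gamma\quad\text{for every free }y.
\ee

Let $f$ be a coordinate function, viewed as a diagonal matrix, and let $J=S^*fS-f$. Then $J$ is Hermitian, $J_{yy}$ is a component of $d_y$, and
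\be\label{6.2}
(SJ)_{ya}=(f_y-f_a)S_{ya},\qquad\Vert J\Vert_{HS}^2=2\cE(f).
\ee
The next lemma shows that $\Gamma$ also controls the off-diagonal part of $J$.

\begin{lemma}\label{L7}
For all free sites $a,x,y$, we have $|S_{ay}S_{yx}J_{xa}|\le C\sqrt\Gamma$.
\end{lemma}

\begin{proof}
Close a free site $y$ with $\ve_y>0$. Adding a constant to $f$ does not change $J$, so assume $f_y=0$. By \eqref{5.2}, for $a,x\ne y$,
\be\label{6.3}
J'_{xa}=J_{xa}+\beta S_{ya}J_{xy}+\overline{\beta S_{yx}}\,J_{ya}+|\beta|^2\,\overline{S_{yx}}\,S_{ya}J_{yy}.
\ee
Since $|S_{yx}S_{ya}|\le\ve_y$, the last term has mean modulus at most $|J_{yy}|\le\sqrt\Gamma$.

First take $x=a$. The two middle terms add up to $2\Re(\beta S_{ya}J_{ay})$, whose integral against $\bar z$ is $S_{ya}J_{ay}$. Also $\E|J'_{aa}|\le\E\sqrt{\Gamma'}\le\sqrt\Gamma$ by \eqref{6.1}. Hence
\be\label{6.4}
|S_{ya}J_{ya}|\le3\sqrt\Gamma
\ee
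in every state and for all free $a,y$. The cases $a=y$ and $\ve_y=0$ follow directly from \eqref{6.1}. This proves the lemma when two of the three sites coincide.

Now let $a,x,y$ be distinct, with $\ve_y>0$, and close $y$. By \eqref{5.2}, \eqref{5.3} and \eqref{6.3}, both $S'_{xa}$ and $J'_{xa}$ are trigonometric polynomials of degree at most one in $\omega$, $|\omega|=1$. They satisfy
$$
\sup_\omega|S'_{xa}|\ge\frac{|S_{xy}S_{ya}|}{\ve_y},\qquad
\sup_\omega|J'_{xa}|\ge|\E J'_{xa}|\ge|J_{xa}|-\sqrt\Gamma.
$$
By compactness, any two such polynomials obey $\int|P_1P_2|\ge c\Vert P_1\Vert_\infty\Vert P_2\Vert_\infty$. The law of $\omega$ has density at least $\ve_y/4$ with respect to normalized arc length. Applying \eqref{6.4} in the new state,
$$
3\sqrt\Gamma\ge\E|S'_{xa}J'_{xa}|\ge c\,|S_{xy}S_{ya}|\big(|J_{xa}|-\sqrt\Gamma\big).\qedhere
$$
\end{proof}

Let $m$ be a large odd integer, $k_0=\lfloor\log_{31}m\rfloor$, and $L_k=31^km^2$ for $0\le k\le k_0$. Let $Q_k\supset D_k^+\supset D_k$ be the squares centered at $0$ with $L_k$, $L_k-2m+2$ and $L_k-2m$ sites on a side. We call $Q_k\setminus D_k$ the \emph{frame} of $Q_k$. A quantity is \emph{negligible} if it is at most $Cm^Ce^{-cm}$.

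Consider a state on $Q_{k+1}$, or on a larger $Q_j$, in which $D_{k+1}\setminus Q_k$ is closed and all other sites outside $D_k$ are fresh. The values on $D_k$ are arbitrary. Its conductance is
\be\label{6.5}
g=\sum_{a\in Q_k,\ b\notin D_{k+1}}T_{ab}.
\ee
Let $g_k$ be the same sum computed for the domain $P_k=Q_{k+1}\setminus D_k^+$. It depends only on the variables in $P_k$, and
\be\label{6.6}
g-g_k\ \text{ is negligible.}
\ee
Indeed, by Lemma \ref{L6} the pairs with $\varrho(a,b)\ge m/4$ contribute negligibly to both sums. For the other pairs, the two frames force $a\in P_k$ and $\varrho(a,\partial P_k)\ge m/2$, so \eqref{5.6} applies.

\begin{lemma}\label{L8}
Uniformly in $E$, in the law of $U$ and in large $m$,
$$
\sum_{k<k_0}\big(\E\min(1,g_k)\big)^{63}\le C.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: the energy has little to lose.} Let $e_k$ be $L_k^{-2}\E\cE$ for the square $Q_k$ with $D_k$ closed and the frame fresh. By \eqref{5.5} and Lemma \ref{L6}, applied to the state in which all sites are fresh, $0\le e_k\le C$.

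Fix $k$, and put $L=L_k$ and $Q=Q_{k+1}$. Tile $Q$ by $31^2$ translates of $Q_k$, and close the translate of $D_k$ in each tile. This is our initial state, marked by the subscript $0$. If $a$ is within distance $m/2$ of the boundary of its tile, then $M_a\le C$ by Lemma \ref{L6}. For the other $a$, \eqref{5.6} shows that $M_a$ differs negligibly from its value in the isolated tile. Hence
$$
\E\cE_0\le L_{k+1}^2e_k+CmL\le CL^2.
$$
Let $\cF$ be the union of the frames of $Q_k$ and $Q_{k+1}$. After all free sites are closed, the expected energy is still at least $L_{k+1}^2e_{k+1}$, by \eqref{5.5}. Therefore
$$
\eta_k:=L^{-2}\E\Gamma_0+\frac1m\le31^2(e_k-e_{k+1})+\frac Cm,\qquad\text{so that}\quad\sum_{k<k_0}\eta_k\le C.
$$
It suffices to prove $\E\min(1,g_k)\le C\eta_k^{1/63}$. We may assume $\eta_k<1$, and we put $\alpha=\eta_k^{1/21}$.

\emph{Step 2: removing all but boundedly many open sites.} Fix a smooth $\chi:\mathbb R^2\to[0,1]$ which vanishes for $|x|_\infty\le2$ and equals $1$ for $|x|_\infty\ge4$. We measure long jumps by
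$$
\cT=\sum_{a,b}T_{ab}\,\chi\Big(\frac{a-b}L\Big).
$$
Initially $\cT$ is negligible, since points at distance $\ge2L$ are separated by a fresh corridor. For smooth $h$, Taylor's formula gives
$$
\Big|\sum_aq_ah(a)\Big|\le|d_y|\,\Vert\nabla h\Vert_\infty+M_y\Vert\nabla^2h\Vert_\infty.
$$
Apply this in both variables to \eqref{5.4}. A move at $y$ then raises $\cT$ on average by at most $C\tau(L^{-2}|d_y|^2+L^{-4}M_y^2)$. So after any adapted sequence of moves at free sites,
\be\label{6.7}
\E\cT\le C\eta_k+CL^{-4}\,\E\sum_{\text{moves}}\tau M_y^2.
\ee

We proceed in two rounds. Call $M_y/\ve_y$ the \emph{range} of $y$, taken to be $0$ if $\ve_y=0$. In the first round, we close the open free site of smallest range, and repeat as long as that range is at most $\alpha L^2$.

Let $\mathcal N=\sum_{y\text{ free}}\ve_y$. By \eqref{5.4}, closing $y$ lowers $\mathcal N$ on average by at least $\ve_y$. Let $0<t\le\alpha L^2$. At the first moment when all open free sites have range $>t$, we have $\mathcal N\le2\cE/t$. No site of range $>t$ is closed before that moment. Hence
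$$
\E\sum_{\text{first round}}\ve_y\,\mathbf 1_{\{M_y/\ve_y>t\}}\le\frac{2\E\cE_0}t\le\frac{CL^2}t.
$$
Integrating against $2t\,dt$ over $[0,\alpha L^2]$ shows that the first round contributes at most $C\alpha L^4$ to $\E\sum\tau M_y^2$. At the end of the round, $\E\mathcal N\le C/\alpha$.

In the second round, put $\theta=\alpha^2$ and visit each remaining open free site once, in a fixed order. If $\ve_y\ge\theta$, leave it. Otherwise move it until it is closed or $\ve_y$ reaches $\theta$. By \eqref{5.3}, the latter happens with probability
$$
\pi_y=\frac{\log(1-\ve_y)}{\log(1-\theta)},\qquad\text{and}\qquad(1-\theta)\frac{\ve_y}\theta\le\pi_y\le\frac{\ve_y}\theta.
$$
By \eqref{5.4}, $\tau\ve_y^2=\ve_y-\theta\pi_y\le\theta\ve_y$. Since $M_y\le CL^2\ve_y$, we get $\tau M_y^2\le CL^4\theta\ve_y$. Each $\ve_y$ is a supermartingale, so the values $\ve_y$ at the times of the visits have a sum of mean at most $C/\alpha$. Thus the second round also contributes at most $C\alpha L^4$. The number $n$ of free sites left open has mean at most $C/\alpha\theta$.

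After the two rounds we therefore have
\be\label{6.8}
\E\cT\le C\alpha,\qquad\E n\le C\alpha^{-3},\qquad\E\cE\le CL^2,\qquad\E\Gamma\le\alpha^{21}L^2.
\ee

\emph{Step 3: the remaining sites do not conduct.} Let $\mathcal R=\{5L\le|x|_\infty\le10L\}$. It is at distance at least $4L$ from $\cF$, so $\Vert R_{\mathcal R}SR_\cF\Vert_{HS}^2\le\cT$. Let $y\in\mathcal R$ and $a$ be open free sites. Split the sum $(SJ)_{ya}=\sum_xS_{yx}J_{xa}$ according to whether $x\in\cF$, and multiply by $|f_y-f_a||S_{ya}|$. By \eqref{6.2} and Lemma \ref{L7},
$$
T_{ya}(f_y-f_a)^2\le|(SR_\cF J)_{ya}|^2+CLn\sqrt\Gamma.
$$
Sum over the at most $n^2$ such pairs and over both coordinates:
\be\label{6.9}
\sum_{y\in\mathcal R,\ a\text{ free}}T_{ya}|y-a|^2\le2\cT\cE+CLn^3\sqrt\Gamma.
\ee

Let $\varphi$ be an $L^{-1}$-Lipschitz function with values in $[0,1]$, equal to $1$ for $|x|_\infty\le5L$ and to $0$ for $|x|_\infty\ge10L$. A pair on which $\varphi$ differs either has distance at least $4L$, or consists of a point of $\mathcal R$ and a free site. So \eqref{6.9} gives
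$$
\cE(\varphi)\le\cT\big(1+2L^{-2}\cE\big)+CL^{-1}n^3\sqrt\Gamma.
$$
By \eqref{6.8} and Markov's inequality, outside an event of probability $C\alpha^{1/3}$ we have
$$
\cT\le\alpha^{2/3},\qquad\cE\le\alpha^{-1/3}L^2,\qquad n\le\alpha^{-10/3},\qquad\Gamma\le\alpha^{62/3}L^2,
$$
and then $\cE(\varphi)\le C\alpha^{1/3}$.

Finally, close all remaining free sites. Then $\cE(\varphi)$ becomes the conductance \eqref{6.5}. By \eqref{5.5} and \eqref{6.6},
$$
\E\min(1,g_k)\le C\alpha^{1/3}=C\eta_k^{1/63}.\qedhere
$$
\end{proof}

The dimension entered through the bound $\E\cE_0\le CL^2$.

\section{Decay of the Green's function}

Write $G_\Lambda=(H_\Lambda-E)^{-1}$ for the Green's function with the true potential.

\begin{lemma}\label{L9}
Let $Q=Q_{k_0}$ and $L=L_{k_0}$. For $m\ge m_0(\lambda)$, all $E$ and all $y$ in the frame of $Q$,
$$
\E|G_Q(0,y)|^{1/8}\le L^{-5}.
$$
\end{lemma}

\begin{proof}
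Let $X_k=G(0,0)$ in the state on $Q$ in which $D_k$ is closed and all other sites are fresh. Put $\rho_k=\Im X_k$. The imaginary part of $G(0,0)$ is a nonnegative harmonic function of each open variable, hence a supermartingale. In particular $\E\rho_0^{1/8}\le\lambda^{-1/8}$.

Condition on $U$ and on the values in $D_k$, and assume $\rho_k>0$. Put
$$
r=\frac{X_{k+1}-X_k}{X_{k+1}-\bar X_k},\qquad\text{so that}\qquad\frac{\rho_{k+1}}{\rho_k}=\frac{1-|r|^2}{|1-r|^2}.
$$
As a function of the variables in $D_{k+1}\setminus D_k$, $r$ is holomorphic, bounded by $1$, and zero when they are all fresh. The function $(1-r)^{-1/2}$ has argument in $[-\pi/4,\pi/4]$. So
$$
\E|1-r|^{-1/2}\le\sqrt2\,\E\Re(1-r)^{-1/2}\le\sqrt2.
$$

To estimate $1-|r|^2$, open the origin by adding $-1/\bar X_k$ to $w_0$. By the first identity of \eqref{3.1}, with $\xi=\delta_0$ and $z_0=X_k$, we have $|S_{00}|=|r|$ once $D_{k+1}\setminus D_k$ is closed. At that point the origin is the only open site of $Q_k$, so $1-|r|^2=\cE(\mathbf 1_{Q_k})$.

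Close $D_{k+1}\setminus Q_k$ first. Then $\cE(\mathbf 1_{Q_k})$ is the conductance \eqref{6.5}. Closing the frame of $Q_k$ afterwards does not increase it on average. By \eqref{6.6},
$$
\E(1-|r|^2)\le Y_k:=\E\big[\min(1,g_k)\,\big|\,U\big]+\frac1m.
$$
H\"older's inequality now gives
\be\label{7.1}
\E\big[\rho_{k+1}^{1/8}\,\big|\,U,Z|_{D_k}\big]\le\min\big(1,CY_k^{1/8}\big)\,\rho_k^{1/8}.
\ee
This also holds if $\rho_k=0$.

The variables $Y_k$ with $k$ even are independent, since the sets $P_k$ are disjoint. By Lemma \ref{L8}, at least $k_0/4$ of them have mean at most $Ck_0^{-1/63}$. Iterating \eqref{7.1},
$$
\E\rho_{k_0}^{1/8}\le C\big(Ck_0^{-1/504}\big)^{k_0/4}.
$$
This decays faster than any power of $m$, whereas $L\le m^3$.

Let $\tilde G$ be the Green's function with $D_{k_0}$ closed and the frame fresh. Then $\rho_{k_0}=\lambda\sum_x|\tilde G(0,x)|^2$ and
$$
G_Q(0,y)=\tilde G(0,y)-\sum_x\tilde G(0,x)\,\lambda(Z_x+i)\,G_Q(x,y),
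$$
both sums being over the frame. By H\"older's inequality and \eqref{1.5},
$$
\E|G_Q(0,y)|^{1/8}\le CL^2\big(\E\rho_{k_0}^{1/8}\big)^{1/2},
$$
and the lemma follows.
\end{proof}

It remains to iterate Lemma \ref{L9}, in the manner of the finite volume criteria of \cite{A-S-F-H}. Let $\Lambda$ be a finite subset of $\Z^2$, or of $\Z\times\Z_W$ with $W\ge L+5$. Let $Q$ now denote the translate of $Q_{k_0}$ centered at $x$, and let $Q^1,Q^2$ be $Q$ enlarged by one and two layers. Assume that $Q^2\subset\Lambda$ and $y\notin Q^2$.

Modify $H_\Lambda$ as follows. On $Q^1$, replace $V$ by an independent copy. On $Q^2\setminus Q^1$, replace $\lambda Z$ by $-i\lambda$. Let $\phi$ be the column $y$ of the resulting Green's function. It is independent of $V|_{Q^1}$ and of $Z|_{Q^2}$. By subharmonicity in the variables on $Q^2\setminus Q^1$,
$$
\E|\phi(b)|^{1/8}\le\E|G_\Lambda(b,y)|^{1/8}.
$$
The function $(H_\Lambda-E)(\mathbf 1_{\Lambda\setminus Q^1}\phi)-\delta_y$ is supported in $Q^2\setminus Q$. At a site $a$ it is bounded by $C(1+|Z_a|)\max_{Q^2}|\phi|$. Apply $G_\Lambda$, evaluate at $x$, and expand $G_\Lambda(x,a)$ over the edges $(v,v')$ leaving $Q$. This gives
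$$
|G_\Lambda(x,y)|\le C\sum_{a\in Q^2\setminus Q}\ \sum_{(v,v')}\ \sum_{b\in Q^2}(1+|Z_a|)\,|G_Q(x,v)|\,|G_\Lambda(v',a)|\,|\phi(b)|.
$$
There are at most $CL^4$ terms. Take the power $1/8$, and average first over $Z|_{Q^2\setminus Q}$, using Cauchy--Schwarz and \eqref{1.5}. The remaining factors $G_Q$ and $\phi$ are independent. By Lemma \ref{L9}, for a fixed large $m=m(\lambda)$,
\be\label{7.2}
\E|G_\Lambda(x,y)|^{1/8}\le\frac CL\max_{b\in Q^2}\E|G_\Lambda(b,y)|^{1/8}\le\frac12\max_{b\in Q^2}\E|G_\Lambda(b,y)|^{1/8}.
\ee

\begin{corollary}\label{C10}
Let $V$ be as in \eqref{1.3}. There are $c,C,W_0>0$, depending only on $\lambda$, with the following properties.

For every $E\in\mathbb R$ and every finite subset $\Lambda$ of $\Z^2$, or of $\Z\times\Z_W$ with $W\ge W_0$,
\be\label{7.3}
\E|G_\Lambda(x,y)|^{1/8}\le C\exp\big(-c\min\{\operatorname{dist}(x,y),\operatorname{dist}(x,\Lambda^c)\}\big).
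\ee
Moreover,
$$
\gamma_W(E)\ge c\quad\text{for all }W\ge1,\ E\in\mathbb R.
$$
\end{corollary}

\begin{proof}
Iterating \eqref{7.2} and ending with \eqref{1.5} gives \eqref{7.3}.

Let $W\ge W_0$ and $\Lambda=[-N,N]\times\Z_W$. By \eqref{7.3} and the Borel--Cantelli lemma, almost surely for all large $N$ we have $|G_\Lambda(x,y)|\le e^{-cN}$ whenever $x$ lies in the slices $0,1$ and $y$ in the slices $\pm N$. By Oseledets' theorem there is a nonzero solution of $H\psi=E\psi$ with $\Vert\psi_n\Vert\le e^{\gamma_W|n|+o(|n|)}$ as $n\to\pm\infty$. Expressing $\psi_0,\psi_1$ through $G_\Lambda$ and $\psi_{\pm(N+1)}$ yields
$$
0<\Vert\psi_0\Vert+\Vert\psi_1\Vert\le e^{(\gamma_W-c)N+o(N)}.
$$
Hence $\gamma_W\ge c$. For $W<W_0$, use Corollary \ref{C5}.
\end{proof}

\end{document}
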